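\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ids}{\mathcal{N}}
\newcommand{\dom}{\mathcal{S}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\dip}{\mathbf{p}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Xc}{X^{\mathrm{c}}}
\newcommand{\Xn}{X^{\mathrm{i}}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{The Gade singularity of a planar Dirac operator\\ with random mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

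\begin{document}
\maketitle

\begin{abstract}
We study the density of states near zero energy of a two-dimensional Dirac
operator with chiral symmetry. The mass is infinite on a periodic array of discs
and has an independent uniform phase on each disc. We prove that the integrated
density of states lies between $\exp(-c_1|\log E|^{2/3})$ and
$\exp(-c_2|\log E|^{2/3})$, with explicit constants. For this operator, this
establishes the exponent $2/3$ predicted by Motrunich, Damle and Huse and excludes
the exponent $1/2$ predicted by Gade. The proof applies Boutillier's cycle
expansion for pattern densities in dimer models to the zeros of a zero mode.
\end{abstract}

\section{Introduction}

\subsection{A Dirac operator with random mass}

Fix $a\in(0,\frac12)$ and identify $\RR^2$ with $\CC$. For
$k\in(\ZZ+\frac12)^2$, let $B_k$ be the closed disc of centre $k$ and radius $a$.
Its boundary $C_k$ is oriented counterclockwise and has unit normal
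$n(z)=(z-k)/a$. The \emph{perforated plane} is
$\Omega_\infty=\CC\setminus\bigcup_kB_k$.

The disorder is a family $t=(t_k)$ of independent uniform variables in $\RR/\ZZ$.
Let $\dom_t$ be the real vector space of smooth, compactly supported functions
$\psi:\overline{\Omega}_\infty\to\CC$ such that
\begin{equation}\label{eq:bc}
\overline{\psi}=e^{2\pi i t_k}\,n\,\psi\qquad\text{on each circle }C_k .
\end{equation}
We denote by $D$ the closure of $2\dbar=\partial_x+i\partial_y$, defined on
$\dom_t$, in the real Hilbert space $L^2(\Omega_\infty;\CC)$. The Hamiltonian is
\[
H=\begin{pmatrix}0&D^*\\ D&0\end{pmatrix}.
\]
After complexification, $D$ acts on pairs $(\psi_1,\psi_2)$ as
$(2\dbar,2\partial)$, with $\psi_2=e^{2\pi it_k}n\psi_1$ on $C_k$. Thus $H$ is a
four-component Dirac operator whose two valleys are coupled at the discs.
Condition \eqref{eq:bc} is an infinite mass boundary condition, in the spirit
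of~\cite{BM}: it is the formal limit as $M\to\infty$ of the equation
$2\dbar\psi=Me^{-2\pi it_k}\overline\psi$ in $B_k$. The operator $H$ is real and
anticommutes with $\mathrm{diag}(1,-1)$, so it belongs to the chiral orthogonal
class. Dirac operators with such a random complex mass are the continuum
description of real random hopping on the honeycomb and $\pi$-flux
lattices~\cite{HWK,GLL}.

For $E>0$, let $\nu_N(E)$ be the largest dimension of a subspace of $\dom_t$ whose
nonzero elements are supported in $(0,N)^2$ and satisfy $\|D\psi\|<E\|\psi\|$.
This is the number of eigenvalues below $E^2$ of $D^*D$ with Dirichlet conditions
on the square. The counts in disjoint squares are superadditive, so
$\EE\nu_M\geq\lfloor M/N\rfloor^2\,\EE\nu_N$. The \emph{integrated density of
states} is
\begin{equation}\label{eq:ids}
\ids(E)=\lim_{N\to\infty}\frac{\EE\,\nu_N(E)}{N^2}
=\sup_N\frac{\EE\,\nu_N(E)}{N^2}.
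\end{equation}

\subsection{The density of states at the band centre}

For the free Dirac operator, $\ids(E)$ is proportional to $E^2$. Chiral disorder
is expected to create many more states near $E=0$. In one dimension this is Dyson's
singularity $\ids(E)\asymp|\log E|^{-2}$. It was found in a solvable
chain~\cite{Dyson} and is now proved in great generality~\cite{KV}.

In two dimensions, Gade~\cite{Gade}, following work with Wegner~\cite{GW},
predicted from a sigma model that
\[
\ids(E)\approx\exp\bigl(-c\,|\log E|^{\theta}\bigr)
\]
with $\theta=1/2$. Guruswamy, LeClair and Ludwig~\cite{GLL} found the same
exponent for Dirac fermions with random mass and random vector potential.
Motrunich, Damle and Huse~\cite{MDH} then argued that $\theta=2/3$. In their
picture, the logarithm of the modulus of a zero mode in a box of size $N$ is a
random surface with variance of order $\log^2N$, like the super-rough surfaces
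predicted in~\cite{TD}. The small energies are governed by the extremes of this
surface, which are of order $\log^{3/2}N$. Mudry, Ryu and Furusaki~\cite{MRF}
recovered $\theta=2/3$ by a renormalization group analysis. See~\cite{EM} for a
review.

These arguments are not rigorous. For lattice operators, the theorem of Craig and
Simon~\cite{CS} gives a general upper bound of order $1/|\log E|$. We know of no
two-dimensional model for which a singularity of Gade's type has been proved, with
any exponent. Our aim is to prove the following.

\begin{theorem}\label{thm:exponent}
For every $a\in(0,\frac12)$, the quantity $-\log\ids(E)$ is of order
$|\log E|^{2/3}$ as $E\to0$.
\end{theorem}

In particular, $\ids$ is continuous at $0$ but not H\"older continuous of any
order. A precise statement is given in section~\ref{sec:statement}.

\subsection{Linear statistics and resonance}

Our method comes from Boutillier's study of pattern densities in dimer
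models~\cite{Bou}. The density of an edge is a linear statistic of a determinantal
process whose kernel is not Hermitian and decays like the inverse of the distance.
Boutillier expands its moments over cycles. The cycles of length at least three
give absolutely convergent integrals. Only the cycles of length two are singular
on the diagonal, and they produce a white noise. He also points out
\cite[\S3.3]{Bou} that the variance of this noise diverges logarithmically when
the kernel does not oscillate, and calls this a resonance.

We show that the Dirac operator is in this resonant situation. In a box, it has a
zero mode with exactly one zero on each circle. These zeros form a determinantal
process with a non-oscillating kernel of order $1/r$, and the logarithm of the
modulus of the zero mode is a linear statistic of them. Resonance multiplies the
usual variance $\log N$ by a second logarithm. The longer cycles are then
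negligible, even for events of polynomially small probability, so that we need no
cancellation between them. This makes the picture of~\cite{MDH} rigorous.

\subsection{Statement of the result and outline of the paper}\label{sec:statement}

Let $\kappa=\kappa(a)>1$ be the effective conductivity of the plane when the discs
are perfect conductors (see \eqref{eq:kappa}), and set
\[
\varrho=\tfrac14\bigl(\kappa-\kappa^{-1}\bigr).
\]

\begin{theorem}\label{thm:main}
For every $a\in(0,\frac12)$ and all sufficiently small $E>0$,
\[
\exp\Bigl(-5\,\bigl(|\log E|/\varrho\bigr)^{2/3}\Bigr)\ \leq\ \ids(E)\ \leq\
\exp\Bigl(-\tfrac14\,\bigl(|\log E|/\varrho\bigr)^{2/3}\Bigr).
\]
\end{theorem}

The constants $5$ and $\frac14$ are not optimal, and we do not prove that
$|\log E|^{-2/3}\log\ids(E)$ converges. The proof uses the boundary condition
\eqref{eq:bc} and the uniform law of the phases. It does not cover random hopping
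on a lattice.

Section~\ref{sec:perf} collects deterministic estimates. The zero modes are
constructed in section~\ref{sec:zero}, and their fluctuations are computed in
section~\ref{sec:fluct}. The two bounds of theorem~\ref{thm:main} are proved in
sections~\ref{sec:lower} and~\ref{sec:upper}. Section~\ref{sec:gauge} shows that
they persist when a random vector potential is added. The last section gives
$\varrho$ in two limiting cases.

\section{The perforated plane}\label{sec:perf}

From now on, $N$ is a large multiple of $3$ and $L=\log N$. We set $Q=(0,N)^2$,
$Q'=(N/3,2N/3)^2$ and $\Omega=Q\cap\Omega_\infty$. The sets of centres lying in
$Q$ and in $Q'$ are $\Lambda$ and $\Lambda'$, and $d_k$ is the distance from $k$
to $\partial Q$. The \emph{cell} $Y_k$ is the unit square centred at $k$, with
$B_k$ removed. We write $Y$ for a fixed cell, and
\[
\jb{x}=1+|x|,\qquad \gamma(x)=\frac{x}{2\pi|x|^2},\qquad\gamma(0)=0 .
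\]
The scalar product and the determinant of two plane vectors are $\alpha\cdot\beta$
and $\alpha\wedge\beta$. The constants $c$ and $C$, and those implied by
$O(\cdot)$, depend only on $a$ unless otherwise stated.

\subsection{Two cell problems}

For $\alpha\in\RR^2$, consider harmonic functions $X$ on $\Omega_\infty$ such that
$X(z)-\alpha\cdot z$ is $\ZZ^2$-periodic. Up to additive constants, there is a
unique such function $\Xc_\alpha$ that is constant on each circle with zero flux
through it (\emph{conducting} discs). There is also a unique such function
$\Xn_\alpha$ with zero normal derivative on the circles (\emph{insulating} discs).
By the symmetries of the square, there are constants $\kappa$ and $\kappa'$ such
that
\begin{equation}\label{eq:kappa}
\int_Y|\nabla\Xc_\alpha|^2=\kappa|\alpha|^2,\qquad
\int_Y|\nabla\Xn_\alpha|^2=\kappa'|\alpha|^2 .
\end{equation}
For $P\in C_k$, define the vector $\dip(P)$ by
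\[
\alpha\cdot\dip(P)=\Xn_\alpha(P)-\frac1{2\pi a}\oint_{C_k}\Xn_\alpha\,|\ud z| .
\]
The function $\dip$ is smooth and periodic, and it is odd under the antipodal map
of each circle. The relation $\kappa\kappa'=1$ below is Keller's
duality~\cite{Kel64}.

\begin{lemma}\label{lem:cell}
The function $\kappa\Xn_{-i\alpha}+i\Xc_\alpha$ is holomorphic. Moreover
$\kappa>1$, $\kappa'=1/\kappa$, and
\begin{equation}\label{eq:area}
\oint_{C_k}(\alpha\cdot\dip)\,\ud(\beta\cdot\dip)
=(1-\kappa^{-2})\,\alpha\wedge\beta .
\end{equation}
\end{lemma}

\begin{proof}
As $\Xc_\alpha$ is constant on the circle, $\int_Y\nabla\Xc_\alpha=\alpha$. The
Cauchy--Schwarz inequality gives $\kappa\geq1/|Y|>1$.

Since the fluxes vanish, there is a single-valued real function $\tilde X$ such
that $\tilde X+i\Xc_\alpha$ is holomorphic. It has a periodic gradient and zero
normal derivative on the circles. By Green's formula and \eqref{eq:kappa}, the
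fluxes of $\nabla\Xc_\alpha$ through a vertical and a horizontal side of $Y$ are
$\kappa\alpha_1$ and $\kappa\alpha_2$. The increments of $\tilde X$ over the
periods $1$ and $i$ are therefore $\kappa\alpha_2$ and $-\kappa\alpha_1$. Hence
$\tilde X=\kappa\Xn_{-i\alpha}$ up to a constant. Conjugate functions have the same
energy, so $\kappa^2\kappa'=\kappa$.

If $f-\alpha\cdot z$ and $g-\beta\cdot z$ are periodic, Stokes' formula reads
\[
\int_{Y_k}\ud f\wedge\ud g=\alpha\wedge\beta-\oint_{C_k}f\,\ud g .
\]
The last integral vanishes for the conducting solutions. Conjugating both
functions does not change $\ud f\wedge\ud g$. So for $f=\Xn_\alpha$ and
$g=\Xn_\beta$ the left side equals $\kappa^{-2}\alpha\wedge\beta$, which gives
\eqref{eq:area}.
\end{proof}

\subsection{Asymptotics of potentials in a box}

For $l\in\Lambda$, let $U_l$ be the potential of a unit charge on the disc $B_l$.
It is harmonic in $\Omega$, zero on $\partial Q$ and constant on each circle, and
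$-\oint_{C_k}\partial_nU_l\,|\ud z|=\delta_{kl}$. Let $V_l$ be the multivalued
real function such that $V_l+iU_l$ is holomorphic. On the circles,
$\ud V_l=-\partial_nU_l\,|\ud z|$ is a signed measure, and
\begin{equation}\label{eq:periods}
\oint_{C_k}\ud V_l=\delta_{kl}.
\end{equation}
Estimates on such measures refer to their densities with respect to arc length.

\begin{lemma}\label{lem:green}
Let $j,k,l\in\Lambda$.
\begin{itemize}
\item[(i)] On $C_k$ we have $\ud V_l=O(\jb{k-l}^{-1})$ and
\[
\ud V_l=\bigl(i\gamma(k-l)\bigr)\cdot\ud\dip
+O\bigl(\jb{k-l}^{-2}+\max(d_k,d_l)^{-1}\bigr).
\]
The density of $\ud V_k$ on $C_k$ is even under the antipodal map, up to
$O(1/d_k)$.
\item[(ii)] There are vectors $\ee_{jk}$ satisfying
\[
\ee_{jk}=O(\jb{k-j}^{-1}),\qquad
\ee_{jk}=\gamma(k-j)+O\bigl(\jb{k-j}^{-2}+d_j^{-1}\bigr),
\]
with the following property. Let $\mu$ be a bounded function supported in $Y_k$,
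with zero integral. Let $v$ be the mean zero solution of $-\Delta v=\mu$ in
$\Omega$ with zero normal derivative on $\partial\Omega$. Then, on $Y_j$,
\[
v=-\kappa\int\mu\,\Xn_{\ee_{jk}}+O\bigl(\|\mu\|_\infty\jb{k-j}^{-2}\bigr).
\]
\end{itemize}
\end{lemma}

\begin{proof}
We use the Bloch wave method of periodic homogenization (see~\cite{CV}) on the
perforated torus of side $2N$, followed by the method of images.

\emph{Fourier sums.} Let $F$ be a smooth function on
$(\RR/2\pi\ZZ)^2\setminus\{0\}$ with values in a Banach space. We say that $F$ has
order $m\in\{0,1\}$ if its derivatives of each order $q\geq0$ are $O(|p|^{-m-q})$.
For $x\in\ZZ^2\cap[-N,N]^2$, put
\[
F_N(x)=(2N)^{-2}\sum_{p\neq0}e^{ip\cdot x}F(p),
\qquad p\in\tfrac\pi N\ZZ^2/2\pi\ZZ^2 .
\]
Cut $F$ into smooth pieces supported in $|p|\asymp1/r$, for $r=1,2,4,\dots$ By
integration by parts, the Fourier coefficients of the piece of index $r$ are
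$O(r^{m-2}(1+|x|/r)^{-3})$. Its contribution to $F_N$ is the $2N$-periodization of
these coefficients, and vanishes for $r>CN$. Summing over $r$, we find that
$F_N(x)=O(\jb{x}^{m-2})$, and that $F_N(x)$ differs from the corresponding Fourier
integral by $O(N^{m-2})$. In particular, take for $F$ the function $-ip/|p|^2$
multiplied by an even cutoff equal to $1$ near $0$. Then $F_N$ is an odd, real
vector field $\gamma_N$, and
\begin{equation}\label{eq:gammaN}
\gamma_N(x)=\gamma(x)+O\bigl(\jb{x}^{-2}+N^{-1}\bigr).
\end{equation}

\emph{Bloch waves.} Consider the form $\int_Y|\nabla u|^2$ on $H^1$ functions
satisfying $u(z+x)=e^{ip\cdot x}u(z)$ for $x\in\ZZ^2$. In the conducting case, we
also require $u$ to be constant on each circle. A source is a bounded linear form
$\mu$ on $H^1(Y)$. Let $F(p)\in H^1(Y)$ be the function in this space such that
$\int_Y\nabla F(p)\cdot\nabla\bar u=\mu(\bar u)$ for all $u$ in the space. The
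potential of $\mu$ on the torus, restricted to the cell $Y+x$, is $F_N(x)$ plus a
term $O(\|\mu\|N^{-2})$ coming from $p=0$. If $\mu(1)\neq0$, a uniform
neutralizing background is understood.

For $p\neq0$ the form is coercive, so $F$ is smooth there. At $p=0$ it has compact
resolvent and its kernel consists of the constants. Analytic perturbation theory
for a simple eigenvalue~\cite[Ch.~VII]{Kato} gives, near $p=0$,
\[
F(p)=\frac{\mu(\overline{\varphi_p})\,\varphi_p}{\int_Y|\nabla\varphi_p|^2}
+(\text{analytic in }p),\qquad \varphi_p=1+iX_p+O(|p|^2).
\]
Here $\varphi_p$ is the lowest eigenfunction, normalized to have mean $1$, and
$X_p$ is $\Xc_p$ or $\Xn_p$, normalized to have mean $0$ on $Y$. The denominator is
analytic and even in $p$. Up to $O(|p|^4)$, it equals $\kappa|p|^2$ in the
conducting case and $|p|^2/\kappa$ in the insulating case.

In the conducting case, let $\mu(u)$ be the average of $u$ on the circle. Modulo
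constant functions, $F(p)$ is $i\Xc_p/(\kappa|p|^2)$ plus a term of order $0$. The
potential on $Y+x$ is therefore
\begin{equation}\label{eq:torusc}
-\kappa^{-1}\Xc_{\gamma_N(x)}+\text{constant}+O(\jb{x}^{-2}).
\end{equation}
In the insulating case with $\mu(1)=0$, the function $F(p)$ is
$-i\kappa\mu(\Xn_p)/|p|^2$ plus a term of order $0$. The potential on $Y+x$ is
then
\begin{equation}\label{eq:torusi}
\kappa\,\mu\bigl(\Xn_{\gamma_N(x)}\bigr)+O(\|\mu\|\jb{x}^{-2}).
\end{equation}
These errors are in the $H^1$ norm of a cell. The error in \eqref{eq:torusc} is
constant on the circle and has constant Laplacian $O(N^{-2})$. By boundary
regularity, the same bound holds for its gradient on the circle. When $\mu$ is a
bounded function, the local estimate for the Neumann problem on a block of nine
cells gives \eqref{eq:torusi} in the uniform norm, with $\|\mu\|_\infty$ in place
of $\|\mu\|$.

\emph{Images.} Let $s$ range over the four maps $(x,y)\mapsto(\pm x,\pm y)$. The
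function $U_l$ is the sum of the conducting potentials of the charges $\det s$
placed at $sl$. The function $v$ is the sum of the four reflections of the
insulating potential of $\mu$. For $s\neq\mathrm{id}$, the distance on the torus
from $k$ to $sl$ is at least $\max(|k-l|,d_k,d_l)$. Part (i) now follows from
\eqref{eq:gammaN}, \eqref{eq:torusc} and lemma~\ref{lem:cell}. For its last
assertion, note that the term $s=\mathrm{id}$ of $U_k$ is invariant under the
half-turn about $k$. Part (ii) follows from \eqref{eq:gammaN} and
\eqref{eq:torusi}, with $\ee_{jk}=\sum_s\gamma_N(k-sj)$.
\end{proof}

\subsection{An energy identity}

We write $\|\psi\|_\partial^2=\sum_k\oint_{C_k}|\psi|^2|\ud z|$.

\begin{lemma}\label{lem:energy}
For every $t$ and every $\psi\in\dom_t$,
\[
\|\nabla\psi\|^2\leq C\bigl(\|D\psi\|^2+\|\psi\|^2\bigr),\qquad
\|\psi\|_{H^1}^2\leq C\bigl(\|D\psi\|^2+\|\psi\|_\partial^2\bigr).
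\]
\end{lemma}

\begin{proof}
We have $|D\psi|^2=|\nabla\psi|^2-2\Im(\overline{\psi_x}\,\psi_y)$. At the point
$k+ae^{i\theta}$, condition \eqref{eq:bc} says that $\psi$ is a real multiple of
$e^{-i\pi t_k-i\theta/2}$. Hence
$\Im(\bar\psi\,\ud\psi)=-\frac12|\psi|^2\ud\theta$ on $C_k$, and Stokes' formula
gives
\[
\|D\psi\|^2=\|\nabla\psi\|^2-\frac1{2a}\|\psi\|_\partial^2 .
\]
It remains to use the trace inequality
$\|\psi\|_\partial^2\leq a\|\nabla\psi\|^2+C\|\psi\|^2$ and the Poincar\'e
inequality $\|\psi\|^2\leq C(\|\nabla\psi\|^2+\|\psi\|_\partial^2)$. Both hold
cell by cell.
\end{proof}

\section{Zero modes}\label{sec:zero}

We prescribe the zeros of the zero mode first, and read off the phases $t_k$
afterwards.

\subsection{Construction}

For $k\in\Lambda$ and $P\in C_k$, let $f(z)=\log|(z-P)/(z-k)|$. Its derivative in
the direction $n$ on $C_k$ is $\pi\delta_P-1/(2a)$. Let $\zeta_k$ be the translate
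to $k$ of a fixed smooth cutoff, equal to $1$ near $B_k$ and supported in the open
unit square centred at $k$. The function $\mu=\Delta(\zeta_kf)$ is smooth in
$\Omega$ and bounded uniformly in $P$. Green's formula gives
\[
\int\mu=0,\qquad\int\mu\,\Xn_\alpha=-\pi\,\alpha\cdot\dip(P).
\]
With $v$ as in lemma~\ref{lem:green}(ii), the function $\zeta_kf+v$ is harmonic in
$\Omega$ and has zero flux around every disc. It is therefore the real part of a
single-valued holomorphic function, which we denote by $\log F_P$. The imaginary
part is constant on $\partial Q$, and we take it to be zero there.

By construction, $F_P$ is smooth up to the circles, and its only zero is a simple
zero at $P$. Its argument is constant on $C_l$ for $l\neq k$. On
$C_k\setminus\{P\}$, its argument differs by a constant from that of
$(z-P)/(z-k)$, and hence from $-\frac12\arg(z-k)$. By lemma~\ref{lem:green}(ii),
for $z\in\overline{Y_j}$,
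\begin{equation}\label{eq:FP}
\log|F_P(z)|=\pi\kappa\,\ee_{jk}\cdot\dip(P)+\delta_{jk}\log|z-P|
+O(\jb{k-j}^{-2}).
\end{equation}

For $\mathbf{P}=(P_k)\in\prod_{k\in\Lambda}C_k$, set $\Psi=\prod_kF_{P_k}$. Write
$P_k=k+ae^{i\theta_k}$. There are real numbers $b_k$ such that
\begin{equation}\label{eq:arg}
\Im\log\Psi(k+ae^{i\theta})=b_k-\theta/2,\qquad\theta_k<\theta<\theta_k+2\pi .
\end{equation}
So $\Psi$ is holomorphic in $\Omega$ and satisfies \eqref{eq:bc} with the phases
$t_k(\mathbf{P})=-b_k/\pi \bmod 1$. Summing \eqref{eq:FP} over $k$, we obtain,
uniformly in $\mathbf{P}$ and in $z\in\overline{Y_j}$,
\begin{equation}\label{eq:amplitude}
\log|\Psi(z)|=Z_j+\log|z-P_j|+O(L),\qquad
Z_j=\pi\kappa\sum_{k\in\Lambda}\ee_{jk}\cdot\dip(P_k).
\end{equation}
The field $k\mapsto\dip(P_k)$ plays the role of the pattern density field
of~\cite{Bou}.

\subsection{The law of the zeros}

The next statement is a form of the classical Jacobi inversion theorem for the
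double of a planar domain (see~\cite[Ch.~VI]{Fay}). We give a direct proof.

\begin{proposition}\label{prop:det}
The map $\mathbf{P}\mapsto t(\mathbf{P})$ is a diffeomorphism from
$\prod_{k\in\Lambda}C_k$ onto $(\RR/\ZZ)^\Lambda$. If $t$ is uniform, then
$\mathbf{P}$ has law $\det[\ud V_l(P_k)]_{k,l\in\Lambda}$. Consequently, for
bounded measurable functions $f_k$ on $C_k$,
\begin{equation}\label{eq:det}
\EE\prod_{k\in\Lambda}\bigl(1+f_k(P_k)\bigr)
=\det\Bigl[\delta_{kl}+\oint_{C_k}f_k\,\ud V_l\Bigr]_{k,l\in\Lambda}.
\end{equation}
In particular, $P_k$ has law $\ud V_k$.
\end{proposition}

\begin{proof}
Apply Cauchy's theorem in $\Omega$ to the form $\log\Psi\,\ud(V_l+iU_l)$, whose
singularities on the boundary are logarithmic. Along the boundary $\ud U_l=0$, and
on $\partial Q$ the function $\log\Psi$ is real. Taking imaginary parts and using
\eqref{eq:periods} and \eqref{eq:arg}, we get
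\[
b_l=\frac12\sum_{k\in\Lambda}\int_{\theta_k}^{\theta_k+2\pi}
\theta\,\ud V_l(k+ae^{i\theta}).
\]
Thus the map is smooth, and $\ud t_l=-\sum_k\ud V_l(P_k)$.

Suppose that its Jacobian vanishes at some $\mathbf{P}$. Then a nontrivial linear
combination $U$ of the $U_l$ satisfies $\partial_nU(P_k)=0$ for every $k$. The
function $U$ is not zero, since its fluxes are its coefficients. It vanishes on
$\partial Q$ and is constant on each circle, so it attains a nonzero global
extremum on a whole circle $C_k$. By Hopf's lemma, $\partial_nU(P_k)\neq0$, a
contradiction.

The map is therefore a covering of one torus by another, and
$\det[\ud V_l(P_k)]$ has constant sign. By multilinearity in the rows and
\eqref{eq:periods}, the integral of this determinant is $1$. So the determinant is
positive and the covering has one sheet. The same multilinearity gives
\eqref{eq:det}.
\end{proof}

From now on, we regard $\mathbf{P}$, $\Psi$ and $Z_j$ as functions of the uniform
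phases $(t_k)_{k\in\Lambda}$.

\section{Fluctuations of the zero mode}\label{sec:fluct}

We normalize the field by setting
\[
\xi_j=\frac{Z_j}{\varrho L^{3/2}} .
\]
This section is devoted to the following estimate.

\begin{proposition}\label{prop:laplace}
Let $j,j'\in\Lambda'$ and $u,u'\in[-10,10]$. If $u'=0$ or $|j-j'|\geq N/10$, then
\[
\log\EE\exp\bigl(L(u\xi_j+u'\xi_{j'})\bigr)=\frac L2\,(u^2+u'^2)+O(\sqrt L).
\]
\end{proposition}

We first compute the first two moments, and then bound the contribution of the
higher ones.

\subsection{The second moment}

\begin{lemma}\label{lem:second}
For $j\in\Lambda'$, we have $\EE Z_j=O(L)$ and $\Var Z_j=\varrho^2L^2+O(L)$. If
$j'\in\Lambda'$ and $|j-j'|\geq N/10$, then $\Cov(Z_j,Z_{j'})=O(L)$.
\end{lemma}

\begin{proof}
Since $\dip$ is odd, lemma~\ref{lem:green}(i) gives $\EE\,\dip(P_k)=O(1/d_k)$.
Hence $|\EE Z_j|\leq C\sum_k\jb{k-j}^{-1}d_k^{-1}$. The cells with $d_k\geq N/6$
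contribute $O(1)$. The others satisfy $|k-j|\geq N/6$ and contribute $O(L)$.

Let $g^j_k=\pi\kappa\,\ee_{jk}\cdot\dip$ and $M^j_{kl}=\oint_{C_k}g^j_k\,\ud V_l$.
Expanding \eqref{eq:det} to second order gives
\begin{equation}\label{eq:cov}
\Cov(Z_j,Z_{j'})=\sum_k\oint_{C_k}g^j_kg^{j'}_k\,\ud V_k
-\sum_{k,l}M^j_{kl}M^{j'}_{lk},
\qquad |M^j_{kl}|\leq\frac{C}{\jb{k-j}\jb{k-l}} .
\end{equation}
The first sum is always $O(L)$.

Suppose that $|j-j'|\geq N/10$. For a fixed value of $x=l-k$, the sum
$\sum_k\jb{k-j}^{-1}\jb{k+x-j'}^{-1}$ is $O(1)$ if $|x|\leq N/20$, and $O(L)$ in
every case. Multiplying by $\jb{x}^{-2}$ and summing over $|x|\leq2N$, we see that
the covariance is $O(L)$.

Now let $j'=j$, and write $r=|k-j|$ and $d=|k-l|$. Three families of pairs $(k,l)$
each contribute $O(L)$ to the second sum in \eqref{eq:cov}:
\begin{itemize}
\item those with $d=0$, since $\sum_k\jb{r}^{-2}=O(L)$;
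\item those with $d>r/2$, since
$\sum_{l:\,d>r/2}\jb{l-j}^{-1}\jb{d}^{-2}\leq C/\jb{r}$;
\item those with $d\leq r/2$ and $r>N/6$, since each term is
$O(N^{-2}\jb{d}^{-2})$.
\end{itemize}
For the remaining pairs, $1\leq d\leq r/2$ and $d_k\geq N/6$. We apply
lemma~\ref{lem:green} and \eqref{eq:area}, noting that
$\alpha\wedge i\beta=\alpha\cdot\beta$ and
$\pi\kappa(1-\kappa^{-2})=4\pi\varrho$. This shows that $M^j_{kl}$ and $-M^j_{lk}$
are both equal to
\[
4\pi\varrho\;\gamma(k-j)\cdot\gamma(k-l)
+O\Bigl(\frac1{rd}\Bigl(\frac1d+\frac dr+\frac rN\Bigr)\Bigr).
\]
The errors contribute at most
$C\sum r^{-2}d^{-2}(1/d+d/r+r/N)=O(L)$. The main terms are squares, so nothing
cancels; this is the resonance. By the symmetry of the lattice,
\[
\sum_{l:\,1\leq d\leq r/2}\bigl(\gamma(k-j)\cdot\gamma(k-l)\bigr)^2
=\frac{1}{4\pi^2r^2}\Bigl(\frac{\log r}{4\pi}+O(1)\Bigr).
\]
The sum of this expression over the $k$ with $2\leq r\leq N/6$ is
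$L^2/(16\pi^2)+O(L)$. Multiplying by $(4\pi\varrho)^2$ gives the variance.
\end{proof}

\subsection{Higher moments}

\begin{lemma}\label{lem:higher}
Let $Z=uZ_j+u'Z_{j'}$, with $j,j'\in\Lambda'$ and $u,u'\in[-10,10]$. For real $s$
with $|s|\leq c$,
\[
\log\EE e^{sZ}=s\,\EE Z+\frac{s^2}2\Var Z+O(|s|^3L^2).
\]
\end{lemma}

\begin{proof}
We have $Z=\sum_kg_k(P_k)$ with $|g_k|\leq C\omega_k$, where
$\omega_k=\jb{k-j}^{-1}+\jb{k-j'}^{-1}$. By \eqref{eq:det},
$\EE e^{sZ}=\det(I+T)$, where
\[
T_{kl}=\oint_{C_k}(e^{sg_k}-1)\,\ud V_l,\qquad
|T_{kl}|\leq\frac{C|s|\,\omega_k}{\jb{k-l}}\quad\text{for complex }|s|\leq1 .
\]
The trace of $T^m$ is a sum over cycles of length $m$. Its modulus is at most
$(C|s|)^m\tr K^m$, where $K$ is the symmetric matrix
$K_{kl}=\sqrt{\omega_k\omega_l}/\jb{k-l}$.

The convolution estimate
$\sum_l\jb{l-j}^{-3/2}\jb{k-l}^{-1}\leq C\jb{k-j}^{-1/2}$ shows that
$\sum_lK_{kl}\omega_l\leq C\omega_k$. By Schur's test, $\|K\|\leq C$. Moreover,
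\[
\tr K^2=\sum_{k,l}\frac{\omega_k\omega_l}{\jb{k-l}^2}
\leq CL\sum_k\omega_k^2\leq CL^2 .
\]
Therefore $|\tr T^m|\leq(C|s|)^mL^2$ for every $m\geq2$. We also have
$\tr T=s\,\EE Z+O(|s|^2L)$. It follows that
\[
\log\det(I+T)-s\,\EE Z=\sum_{m\geq1}\frac{(-1)^{m-1}}m\tr T^m-s\,\EE Z
\]
is analytic and bounded by $CL^2$ in a disc $|s|\leq2c$. Cauchy's estimate for the
Taylor remainder of order three gives the lemma.
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop:laplace}]
Take $s=1/(\varrho\sqrt L)$ in lemma~\ref{lem:higher} and insert the estimates of
lemma~\ref{lem:second}.
\end{proof}

By Markov's inequality, for fixed $b\in(0,10]$ and uniformly in $j\in\Lambda'$,
\begin{equation}\label{eq:tail}
\PP\bigl[\,|\xi_j|>b\,\bigr]\leq N^{-b^2/2+o(1)}.
\end{equation}

\section{The lower bound}\label{sec:lower}

Both bounds of theorem~\ref{thm:main} will follow from estimates on the smallest
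singular value of $D$ in the square $Q'$,
\[
\sigma_N=\inf\bigl\{\|D\psi\|/\|\psi\|\ :\ \psi\in\dom_t\setminus\{0\},\
\mathrm{supp}\,\psi\subset Q'\bigr\}.
\]

\begin{proposition}\label{prop:lower}
For every small $\varepsilon>0$ and all large $N$,
\[
\PP\Bigl[\sigma_N<\exp\bigl(-(\tfrac32-2\varepsilon)\varrho L^{3/2}\bigr)\Bigr]
\geq N^{-9/2-4\varepsilon}.
\]
\end{proposition}

\begin{proof}
Let $o$ be a point of $\Lambda'$ nearest to the centre of $Q'$. Let
$\Gamma\subset\Lambda'$ be the set of centres of the cells that touch
$\partial Q'$. It has $O(N)$ elements, all at distance at least $N/10$ from $o$.
Consider the event
\[
\mathcal{A}=\Bigl\{|\xi_o-3|\leq\varepsilon,\ \
\max_{j\in\Gamma}\xi_j\leq\tfrac32\Bigr\}.
\]
Let $\tilde\PP$ be the probability measure with density proportional to
$e^{3L\xi_o}$. By proposition~\ref{prop:laplace}, for $|u|\leq2$ and $j\in\Gamma$,
\[
\tilde\EE\,e^{Lu(\xi_o-3)}=N^{u^2/2+o(1)},\qquad
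\tilde\EE\,e^{Lu\xi_j}=N^{u^2/2+o(1)}.
\]
Markov's inequality and a union bound give
$\tilde\PP[\mathcal{A}^c]\leq N^{-\varepsilon^2/2+o(1)}+N^{1-9/8+o(1)}$, which
tends to $0$. Hence
\[
\PP[\mathcal{A}]\geq\tilde\PP[\mathcal{A}]\;e^{-3L(3+\varepsilon)}\;
\EE e^{3L\xi_o}=N^{-9/2-3\varepsilon+o(1)}.
\]

Let $\zeta$ be a real smooth function supported in $Q'$, with bounded gradient,
equal to $1$ on the cells of $\Lambda'\setminus\Gamma$. Since $\zeta$ is real,
$\psi=\zeta\Psi$ belongs to $\dom_t$. The function $D\psi=2(\dbar\zeta)\Psi$ is
supported in the cells of $\Gamma$. On $\mathcal{A}$, formula
\eqref{eq:amplitude} gives
\[
\|D\psi\|\leq N^C\exp\bigl(\tfrac32\varrho L^{3/2}\bigr),\qquad
\|\psi\|\geq\|\Psi\|_{L^2(Y_o)}\geq
N^{-C}\exp\bigl((3-\varepsilon)\varrho L^{3/2}\bigr),
\]
and the proposition follows.
\end{proof}

Given a small $E$, let $N$ be the smallest multiple of $3$ such that
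$(\frac32-2\varepsilon)\varrho L^{3/2}\geq|\log E|$. By \eqref{eq:ids},
\[
\ids(E)\geq N^{-2}\,\PP[\sigma_N<E]\geq
\exp\bigl(-(\tfrac{13}2+4\varepsilon)L\bigr).
\]
Since $\frac{13}2(\frac23)^{2/3}=4.96\ldots<5$, a small enough choice of
$\varepsilon$ gives the lower bound of theorem~\ref{thm:main}.

\section{The upper bound}\label{sec:upper}

\subsection{The smallest singular value in a square}

\begin{proposition}\label{prop:upper}
For every $\varepsilon>0$ and all large $N$,
\[
\PP\Bigl[\sigma_N<\exp\bigl(-(7+\varepsilon)\varrho L^{3/2}\bigr)\Bigr]
\leq CN^{-2}.
\]
\end{proposition}

We shall recover the values of $\psi$ on the circles from $D\psi$, by integrating
against a solution of the adjoint problem that has a pole. This solution is a
deterministic function multiplied by a zero mode for shifted phases. The shifted
phases are again uniform, so section~\ref{sec:fluct} applies to them.

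\begin{proof}
\emph{A representation formula.} Fix $k\in\Lambda'$ and $w\in C_k$. Let $w^*$ be
the antipode of $w$, and set $R=F_{w^*}/F_w$. This deterministic function has a
simple pole at $w$, and its argument is constant modulo $\pi$ on every circle.
Write $\overline R=e^{2\pi i\tau_l}R$ on $C_l$. By \eqref{eq:FP},
\begin{equation}\label{eq:R}
|\mathrm{Res}_wR|\geq c,\qquad |R(z)|\leq C\,q(z,w),\qquad
\text{where } q(z,w)=\max(1,|z-w|^{-1}).
\end{equation}
The phases $t'_l=\frac12-t_l-\tau_l$, $l\in\Lambda$, are independent and uniform.
Let $\Psi'$, $P'_l$ and $\xi'_l$ be the objects associated with them, and set
$\Phi=R\Psi'$. On $C_l$ we have $\overline\Phi=-e^{-2\pi it_l}n\Phi$.

Let $\psi\in\dom_t$ be supported in $Q'$. Along the circles $\ud z=in|\ud z|$, so
the form $\psi\Phi\,\ud z$ is real there. Letting $z\to w$ along $C_k$ shows that
$\psi(w)\,\mathrm{Res}_w\Phi$ is real. Apply Stokes' formula to
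$\psi\Phi\,\ud z$ in $\Omega$, with a shrinking disc around $w$ removed, and take
imaginary parts. This gives
\begin{equation}\label{eq:repr}
\pi\,\psi(w)\,\mathrm{Res}_w\Phi=-\Re\int_\Omega\Phi\,D\psi .
\end{equation}

\emph{Good points.} We call $w$ \emph{good} if
\[
\max_{j\in\Lambda'}\xi'_j\leq4,\qquad\xi'_k\geq-3,\qquad|w-P'_k|\geq N^{-4}.
\]
The law of $P'_k$ has a bounded density by lemma~\ref{lem:green}(i). Together with
\eqref{eq:tail}, this shows that, uniformly in $w$,
\[
\PP[w\text{ is not good}]\leq N^{2-8+o(1)}+N^{-9/2+o(1)}+CN^{-4}\leq CN^{-4}.
\]
Put $J=\exp(7\varrho L^{3/2})$. If $w$ is good, then \eqref{eq:amplitude} gives
$|\Psi'(z)|\leq N^CJ\,|\Psi'(w)|$ for all $z\in Q'\cap\Omega$. By \eqref{eq:R} and
\eqref{eq:repr}, for every $\psi$ as above,
\[
|\psi(w)|\leq N^CJ\int_\Omega q(\cdot,w)\,|D\psi| .
\]
The square of the integral is at most
$\int_\Omega q^{3/2}\cdot\int_\Omega q^{1/2}|D\psi|^2$. The integral of $q^{3/2}$
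in $z$ over $\Omega$ is $O(N^2)$, and so is the integral of $q^{1/2}$ in $w$ over
the circles. Therefore, with a larger $C$,
\begin{equation}\label{eq:good}
\int_{\text{good }w}|\psi(w)|^2|\ud w|\leq N^CJ^2\,\|D\psi\|^2 .
\end{equation}

\emph{The other points.} Fix $\delta>0$. By Fubini's theorem and Markov's
inequality, with probability at least $1-C\delta^{-1}N^{-2}$, the set of points
that are not good has length at most $\delta$ on every circle $C_k$ with
$k\in\Lambda'$. The trace map $H^1(Y_k)\to L^4(C_k)$ is bounded. On this event,
these points therefore contribute at most $C\delta^{1/2}\|\psi\|_{H^1}^2$ to
$\|\psi\|_\partial^2$. For a small enough constant $\delta$, this term is absorbed
by the left side of the second inequality of lemma~\ref{lem:energy}. With
\eqref{eq:good}, we obtain $\|\psi\|_{H^1}\leq N^CJ\,\|D\psi\|$ for all
$\psi\in\dom_t$ supported in $Q'$. This proves the proposition.
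\end{proof}

\subsection{From one square to the density of states}\label{sec:glue}

Let $\eta=\exp(-\frac{15}2\varrho L^{3/2})$ and $m=\lceil L^2\rceil$. Tile a large
square of side $MN/3$ by $M^2$ translates $S$ of $Q'$. We say that $S$ is
\emph{regular} if $\|D\varphi\|\geq\eta\|\varphi\|$ for every $\varphi\in\dom_t$
supported in $S$. By proposition~\ref{prop:upper} and translation invariance, each
square fails to be regular with probability at most $CN^{-2}$.

Fix $\delta>0$ with $4\delta<\frac12-a$. Let $\Sigma$ be the
$\delta$-neighbourhood of the sides of the squares. For each $S$, choose a smooth
cutoff $\zeta_S:\CC\to[0,1]$ supported in $S$, equal to $1$ on $S\setminus\Sigma$,
with bounded gradient. Choose also $O(N)$ points $z_i$ on the sides of each
square, so that the discs $B(z_i,2\delta)$ cover $\Sigma$ and the discs
$B(z_i,4\delta)\subset\Omega_\infty$ have bounded overlap.

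We impose two families of linear conditions on a function $\psi\in\dom_t$
supported in the large square.

First, we require $\psi$ to be orthogonal, on each disc $B=B(z_i,4\delta)$, to the
complex polynomials in $z$ of degree less than $m$. This makes $O(Nm)$ conditions
per square. Let $h$ be the orthogonal projection of $\psi$ on the holomorphic
functions in $L^2(B)$. The Cauchy transform is bounded on $L^2(B)$, so
$\|\psi-h\|_{L^2(B)}\leq C\|D\psi\|_{L^2(B)}$. The function $h$ vanishes to order
$m$ at $z_i$, so its norm on $B(z_i,2\delta)$ is at most
$2^{-m}\|\psi\|_{L^2(B)}$. Summing over $i$,
\begin{equation}\label{eq:strip}
\|\psi\|_{L^2(\Sigma)}^2\leq C\bigl(\|D\psi\|^2+4^{-m}\|\psi\|^2\bigr).
\end{equation}

Second, if $S$ is not regular, we require $\zeta_S\psi$ to be orthogonal, in each
cell of $S$, to the eigenfunctions of the Neumann Laplacian of the cell with
eigenvalue below a large constant. This makes $O(N^2)$ conditions for each such
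square. By the first inequality of lemma~\ref{lem:energy}, the constant can be
chosen so that they imply $\|D(\zeta_S\psi)\|\geq\|\zeta_S\psi\|$.

Under all these conditions,
\[
\|\psi\|^2\leq\|\psi\|_{L^2(\Sigma)}^2+\eta^{-2}\sum_S\|D(\zeta_S\psi)\|^2
\leq C\eta^{-2}\bigl(\|D\psi\|^2+\|\psi\|_{L^2(\Sigma)}^2\bigr).
\]
As $4^{-m}\eta^{-2}\to0$, inequality \eqref{eq:strip} gives
$\|D\psi\|\geq c\eta\|\psi\|$ for large $N$. Hence $\nu_{MN/3}(c\eta)$ is at most
the number of conditions, whose expectation is $O(M^2Nm)$. Letting $M\to\infty$,
we get
\[
\ids(c\eta)\leq CL^2e^{-L}.
\]
Given a small $E$, take the largest multiple $N$ of $3$ for which $c\eta\geq E$.
Then $L\sim(\frac2{15})^{2/3}(|\log E|/\varrho)^{2/3}$. Since
$(\frac2{15})^{2/3}=0.26\ldots>\frac14$, this proves the upper bound. The proof of
theorems~\ref{thm:exponent} and~\ref{thm:main} is complete.

\section{Adding a random vector potential}\label{sec:gauge}

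The continuum model of~\cite{HWK,GLL,MRF} contains a random vector potential as
well as a random mass. Let $A=\sum_kA_k(\cdot-k)$, where the $A_k$ are
independent, identically distributed, centred, smooth complex functions,
independent of $t$. We assume that they are bounded in $C^1$ by a constant and
supported in a fixed compact subset of the open cell centred at the origin. In
this section, constants may also depend on their law.

\begin{theorem}
Theorem~\ref{thm:main} holds, with the same $\varrho$, for the operator
$2\dbar-A$ on $\dom_t$.
\end{theorem}

\begin{proof}
We remove $A$ by a complex gauge transformation, as in~\cite{AC}. Regard $A$ as a
vector field. Let $u$ be the mean zero solution of $\Delta u=\mathrm{div}\,A$ in
$\Omega$ with zero normal derivative. The field $A-\nabla u$ is divergence free and
tangent to $\partial\Omega$. So it equals $i\nabla v$ for a real function $v$ that
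takes a constant value $v_k$ on each $C_k$. The function $G=u+iv$ satisfies
$2\dbar G=A$, and therefore
\[
(2\dbar-A)(e^G\varphi)=e^G\,2\dbar\varphi .
\]
Moreover, $e^G\varphi$ satisfies \eqref{eq:bc} with the phases $t_k$ if and only if
$\varphi$ satisfies it with the phases $t_k+v_k/\pi$. These are again independent
and uniform.

By lemma~\ref{lem:green}(ii), on each cell $Y_j$ the function $u$ is within $O(L)$
of a sum over $k$ of independent centred variables of size $O(\jb{k-j}^{-1})$.
Hoeffding's inequality and a union bound give $\sup_\Omega|u|\leq CL$ with
probability at least $1-N^{-10}$. On this event, the smallest singular value of
$2\dbar-A$ in $Q'$ is within a factor $N^{2C}$ of $\sigma_N$, computed for the
shifted phases. So propositions~\ref{prop:lower} and~\ref{prop:upper} remain true
for $2\dbar-A$.

The lower bound follows as before. The argument of section~\ref{sec:glue} also
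applies: the first inequality of lemma~\ref{lem:energy} still holds because $A$ is
bounded, and $A$ vanishes on the discs $B(z_i,4\delta)$ when $\delta$ is small.
\end{proof}

\section{Examples}

The constant $\varrho$ can be read from classical results on the conductivity of a
square array of discs.

\paragraph{Small discs.} Rayleigh's formula~\cite{Ray} gives
$\kappa=1+2\pi a^2+O(a^4)$. Thus $\varrho=\pi a^2+O(a^4)$ is, to first order, the
fraction of the plane covered by the discs. However small this fraction is, the
free behaviour $\ids(E)\asymp E^2$ is destroyed at low enough energy.

\paragraph{Nearly touching discs.} As $a\to\frac12$, Keller's
formula~\cite{Kel63} gives $\kappa\sim\pi(1-4a^2)^{-1/2}$. The coefficients of
$|\log E|^{2/3}$ in theorem~\ref{thm:main} then tend to zero like
$(1-4a^2)^{1/3}$.

\end{document}
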